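# Reachability in one-dimensional pushdown VASS is NEXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reachability and coverability are NEXPTIME-complete for pushdown vector addition systems with one counter. Reachability was known only to be PSPACE-hard and to have an Ackermannian upper bound. In particular, we prove the conjecture of Bizière and Czerwiński that it is elementary. The upper bound describes reachability sets by truncated arithmetic progressions with small bases and periods, adapting the approximation idea that Czerwiński, Jecker, Lasota and Orlikowski introduced for 3-VASS. The lower bound uses the counter as a read-only tape of exponential length.

## 1. Introduction

A *1-PVASS* is a pushdown automaton with one nonnegative counter that cannot be tested for zero. We use the grammar formulation of this model, which is polynomial-time equivalent ([9]; see also [11, Lemma 2.9]).

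A *1-GVAS* is a context-free grammar whose terminals are integers. The *effect* of a word is the sum of its letters. A word is *valid from* $a\in\mathbb N$ if each of its prefixes has effect at least $-a$. Given a grammar and $a,b\in\mathbb N$:

- *Reachability* asks for a generated word that is valid from $a$ and has effect $b-a$.
- *Coverability* asks for a generated word that is valid from $a$ and has effect at least $b-a$.

A grammar is *thin* if no nonterminal derives a word containing two copies of itself.

### Previous results

- Leroux, Sutre and Totzke [9] proved coverability decidable and noted an EXPSPACE upper bound.
- The best lower bound for either problem is PSPACE-hardness, due to Englert et al. [5].
- Bizière and Czerwiński [1] proved reachability decidable, by a reduction to thin grammars, and conjectured that it is elementary. Guttenberg, Keskin and Meyer [8] then proved decidability in every dimension.
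- The best upper bound for reachability is Ackermannian. It combines [1] with bounds for thin grammars of index $k$: first $\mathbf F_{6k-4}$, derived from [7], and then $\mathbf F_{2k}$, by Xue and Fu [12]. The latter paper, from 2026, lists an elementary bound as open even for thin grammars.

### New results

**Theorem 1.** Reachability and coverability for 1-GVAS, and hence for 1-PVASS, are NEXPTIME-complete. This holds for unary and for binary encoding, and hardness holds already for thin grammars.

**Theorem 2.** Every positive instance of size $k$ has a witnessing word of length at most $2^{2^{\mathrm{poly}(k)}}$. There are positive instances of size $\mathrm{poly}(k)$ in which every witness takes the counter above $2^{2^k}$.

### Ideas and credit

The starting point is the key idea of the elementary bound for 3-VASS [3]. A reachability set with no small semilinear description may still be a union of *truncated* linear sets with small bases and periods. Such a description suffices for shortening runs, however large the truncation points are.

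Finite reachability sets of a 1-GVAS can have Ackermannian size. We show that they are nevertheless unions of truncated progressions with singly exponential bases and periods (Theorem 6). The proof is a direct argument on derivation trees and uses no lemma of [3].

From [9] we take weak multiplication, the replacement of very negative subtrees by small ones, the distinction between linear and superlinear growth, and the view of a branch as a run of a 2-VASS. Exponentially long products of fractions that collapse to a short fraction were used in [4] to force long runs in 4-VASS. Our lower bound uses a variant of that device.

The proofs rely on three published results. A *2-VASS* is a finite automaton whose transitions add vectors in $\mathbb Z^2$ to two counters, which must stay nonnegative.

**(F) Flatness** [2, Theorem 1]. Consider a 2-VASS with $q$ states and updates of absolute value at most $u$. If one configuration reaches another, it does so along a path $\alpha_0\beta_1^{e_1}\alpha_1\cdots\beta_r^{e_r}\alpha_r$, where the $\beta_i$ are cycles and $|\alpha_0\beta_1\alpha_1\cdots\beta_r\alpha_r|\le(q+u)^{O(1)}$.

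**(I) Integer programming** [6]. If a system of integer linear inequalities has an integer solution, it has one whose bit length is polynomial in the size of the system.

**(T) Tiling** (see [10, Chapter 20]). The following problem is NEXPTIME-complete. The input is a finite set of tiles, horizontal and vertical compatibility relations, a corner tile, and $k\ge1$ in unary. The question is whether the $2^k\times2^k$ square has a compatible tiling with that tile in its first corner.

Coverability reduces to reachability by appending to the start symbol a nonterminal that generates $(-1)^*$. This preserves thinness. We therefore prove the upper bounds for reachability and the lower bounds for coverability.

## 2. Derivation trees

A terminal written in binary can be replaced by a word of $1$s or of $-1$s, generated by repeated doubling. After padding with zeros and splitting long rules, we may assume that every rule has the form $X\to YZ$ or $X\to e$ with $e\in\{-1,0,1\}$. This takes polynomial time.

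Let $n$ be the number of nonterminals, and put
$$C=2^{n(n+2)}\ge\max(8,n),\qquad D=8C^4 .$$
Logarithms are to base 2.

A *tree* is a binary derivation tree whose nodes are labelled by nonterminals. A leaf labelled $X$ carries a letter $e$ such that $X\to e$ is a rule. The *size* $|t|$ is the length of the yield of $t$. Its effect $\mathrm{eff}(t)$ and its validity are those of the yield. We write $t_v$ for the subtree at a node $v$, and speak of the size and effect of $v$.

A *run* for a triple $(X,a,b)$ is a tree with root label $X$ that is valid from $a$ and has effect $b-a$. In a run, each node $v$ has counter values $\mathrm{in}(v)$ and $\mathrm{out}(v)$ before and after its yield, so it has a triple of its own.

Let $s(X,a,b)$ be the least size of a run for $(X,a,b)$, or $\infty$ if there is none. A run of that size is *minimal*. Every subtree of a minimal run is minimal for its own triple. We use two symmetries.

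- *Shift:* $s(X,a+1,b+1)\le s(X,a,b)$.
- *Mirror:* reversing all rules and negating all terminals turns runs for $(X,a,b)$ into runs of the same size for $(X,b,a)$.

An *$H$-tree* is a tree in which at most one leaf is designated as *long*. The long leaf carries an arbitrary nonempty word over $\{-1,0,1\}$ of length at most $H$, and need not match a rule.

A *context* is a tree in which one leaf, the *hole*, carries no letter. A *pump* is a context of positive size whose root and hole have the same label. It can be inserted at any node with that label.

**Lemma 3 (decomposition).** Every $H$-tree $t$ decomposes into a *base* $H$-tree and a multiset of pumps, with the following properties.

1. Their sizes sum to $|t|$ and their effects sum to $\mathrm{eff}(t)$.
2. The base has at most $C$ leaves. It has the same root label, the same set of labels and the same long leaf (if any) as $t$.
3. Each pump has size at most $C$ and has no long leaf.

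*Proof.* This is Parikh's argument. If no path has more than $n(n+2)$ nodes, then $t$ is its own base.

Otherwise take a subtree whose longest path has exactly $n(n+2)+1$ nodes. It has at most $C$ leaves. Some label occurs at least $n+3$ times on that path. This gives $n+2$ pumps that are disjoint, if holes are not counted as belonging to them.

Mark the long leaf and one node of $t$ for each label that occurs. There are at most $n+1$ marks, so one of the pumps contains none. Remove it and repeat. ∎

By property 2, any number of copies of any of these pumps can be inserted into the base. Among any $d$ integers, some nonempty subfamily sums to $0$ modulo $d$. Therefore:

> **(∗)** For every $d\ge1$, the base together with fewer than $d$ of the pumps gives a tree whose effect is congruent to $\mathrm{eff}(t)$ modulo $d$.

**Lemma 4.** A smallest tree with a given root label and effect $\delta$ has size at most $C|\delta|+2C^4$.

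*Proof.* Decompose the tree. By minimality, no nonempty family of its pumps has total effect zero.

Suppose there are at least $C^2$ pumps of each sign. Then $C$ of them share an effect $e>0$ and $C$ of them share an effect $-f<0$, where $e,f\le C$. Taking $f$ of the former and $e$ of the latter gives total zero, which is impossible.

So one sign occurs fewer than $C^2$ times, and the other then occurs at most $|\delta|+C+C^3$ times. The size is at most $C+C(|\delta|+C+C^2+C^3)\le C|\delta|+2C^4$. ∎

## 3. Reachability sets are unions of truncated progressions

We first show that a run with a large effect has a node that can be shrunk in many ways, with effects in arithmetic progression. The period must be at most $D$, whatever the number $J$ of alternatives and the length $H$ of the long leaf.

**Lemma 5 (flexible node).** There is a polynomial $\tau(J,H)\ge H$ in $C,J,H$, with nonnegative coefficients, such that the following holds for all $J,H\ge1$.

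Let $t$ be an $H$-tree that is valid from $a$ and has $\mathrm{eff}(t)\ge\tau(J,H)$. Then there are a node $v$, integers $0\le d\le D$ and $k\ge-J$, and $H$-trees $r_0,\dots,r_{J-1}$ such that, for each $j$:

1. $|r_j|<|t_v|$, and $r_j$ has the same root label and long leaf as $t_v$ (no long leaf if $t_v$ has none);
2. $\mathrm{eff}(r_j)=\mathrm{eff}(v)+(k+j)d$;
3. replacing $t_v$ by $r_j$ in $t$ gives an $H$-tree valid from $a$;
4. $r_j$ is valid from $\tau(J,H)$, and $|\mathrm{eff}(r_j)|\le\tau(J,H)$.

*Proof.* Put
$$M=H+C+(2C+1)JC,\qquad L=2M+JD,\qquad w=4C^3,\qquad K=(2D+1)J,$$
$$m=w(K+KwM+L+H+1),\qquad \tau=2L+H+(m+1)M.$$
Call a node *high* if its input and all later counter values in $t$ are at least $L$.

**Case 1: some node $v$ has effect less than $-M$.**

Then $\mathrm{in}(v)>M$ and $|t_v|>M$. Decompose $t_v$. The base has size at most $C+H$, so some pump has effect $-d$ with $1\le d\le C$.

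Apply (∗), and insert $0,1,\dots,J-1$ further copies of this pump. The resulting $J$ trees have size at most $C+H+(C+J)C\le M$, so they are valid from $M$. Their effects form a progression with difference $d$. These effects are congruent to $\mathrm{eff}(v)$ modulo $d$ and larger than it, so the replacement only raises later counter values. Listed by increasing effect, the trees satisfy 1–4.

In the remaining two cases we find replacements with effects $\mathrm{eff}(v)+je$ for $j=1,\dots,J$, where $|e|\le D$. After reordering, this gives property 2 with $d=|e|$ and $k\in\{1,-J\}$.

**Case 2: some high node has size at least $M$.**

Descend to a child of size at least $M$ for as long as possible. Leaves have size less than $M$, so we reach a high node $v$ with $M\le|t_v|<2M$.

The decomposition of $t_v$ has at least $(2C+1)J$ pumps, so $J$ of them have the same effect. Rebuild the tree, omitting $1,2,\dots,J$ of these. The results have size less than $2M\le L\le\mathrm{in}(v)$. Later counter values fall by at most $JC\le L$. Properties 1–4 follow.

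**Case 3: neither of the above holds.**

*Choosing the node.* The root has size at least $M$, so it is not high. Hence some counter value is below $L$, whereas the final value is at least $\tau$. Let $\ell$ be the leaf containing the letter that follows the last value below $L$. Then $\mathrm{in}(\ell),\mathrm{out}(\ell)\le L+H$, and all values from $\mathrm{out}(\ell)$ onwards are at least $L$.

The subtrees hanging to the right of the path from the root to $\ell$ are high, so each has size less than $M$. As the final value exceeds $L+H+mM$, this path has at least $m$ edges. Let $v=v_0,v_1,\dots,v_m=\ell$ be its last $m+1$ nodes, and put $x_i=\mathrm{in}(v_i)$. We have
$$\mathrm{out}(v)\le L+H+mM,\qquad \mathrm{in}(v)\le\mathrm{out}(v)+M,\qquad x_{i+1}\ge x_i-M. \tag{1}$$
The last two inequalities hold because Case 1 fails.

*Moves.* Step $i$ consists of $v_i$ and its *side tree*, the subtree at the sibling of $v_{i+1}$. Split the $m$ steps into *windows* of $w$ consecutive steps. In a window whose side trees do not contain the long leaf, we allow the following moves.

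- **(A)** Suppose a left side tree has effect less than $-C$. Take a lowest node in it with effect less than $-C$. This node has effect at least $-2C$, and its input and size both exceed $C$. Replace its subtree by the base of that subtree. The effect increases, by at most $3C$.
- **(B)** Suppose a right side tree has size greater than $C$. It has a subtree of size in $(C,2C]$. Replace that subtree by its base. The effect changes by at most $3C$.
- **(C)** Suppose (A) and (B) do not apply, and the window has nodes $v_i,v_j$ with $i<j$, equal labels and $x_j\le x_i$. Delete steps $i,\dots,j-1$. This deletes a factor to the left of $\ell$ with effect $x_j-x_i\in[-wC,0]$, and a factor to the right of $\ell$ with effect in $[-wC,wC]$.

Each move decreases the size, keeps the long leaf, and changes the total effect by at most $2wC=D$.

*Many windows allow a move.* Consider a window that allows no move and has no long leaf in its side trees. Within it, $x_{i+1}\ge x_i-C$, and $x_i$ strictly increases along the occurrences of each label.

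It follows that $x_j\ge x_i-nC$ for all $i\le j$ in the window. To see this, jump from $i$ to the last occurrence of its label up to $j$, take one step if $j$ has not been reached, and repeat. The jumps lose nothing, and at most $n$ steps are taken.

Some label occurs more than $4C^2$ times among the $w+1$ nodes of the window. So across the whole window, $x$ rises by at least $4C^2-2nC\ge1$.

Now suppose fewer than $K$ windows allow a move. Then all but at most $K$ windows raise $x$, and by (1) each exception lowers it by at most $wM$. Therefore
$$x_m\ge(m/w-K)-KwM=L+H+1,$$
contradicting $\mathrm{in}(\ell)\le L+H$.

So at least $K=(2D+1)J$ windows allow a move. Hence there are $J$ moves, in distinct windows, that change the effect by the same amount $e$.

*Applying the moves.* These moves affect disjoint parts of $t_v$. For $j=1,\dots,J$, apply the first $j$ of them.

Up to the end of $\ell$, no surviving counter value decreases, and every new subtree has size at most $C$ and input greater than $C$. After $\ell$, all values are at least $L-JD-C\ge0$. This proves properties 1–3.

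Each replacement for $t_v$ is valid from $\mathrm{in}(v)$ and has output at most $\mathrm{out}(v)+JD$. By (1), both numbers are at most $\tau$, which proves property 4. ∎

Define
$$T_1=\tau(D+1,1),\qquad T=\tau(D,3T_1+1).$$
Then $T_1\le T\le C^{O(1)}$.

**Theorem 6 (truncated progressions).** Suppose $s(X,a,b)<\infty$ and $b\ge a+T$. Then there is $d\in[1,D]$ such that
$$s(X,a,b')<s(X,a,b)\quad\text{for all } b'\equiv b \pmod d\ \text{ with }\ a+T\le b'<b .$$

Thus the values reachable from $a$ form a union of finite or infinite progressions, with first terms at most $a+T+D$ and differences at most $D$. In the terminology of [3], this set is $(a+T+2D,\,B)$-approximately semilinear for every $B\ge1$.

*Proof.* We hold one flexible node in reserve, shrink the rest of the run until its output is just below $b'$, and then use the reserve to reach $b'$ exactly.

Let $t$ be a minimal run for $(X,a,b)$. Lemma 5, with $J=D+1$ and $H=1$, gives $v,d,k$ and ordinary trees $r_0,\dots,r_D$. Minimality forces $d\ge1$. By properties 3 and 4, every $r_j$ is valid from $g=\min(\mathrm{in}(v),T_1)$.

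Replace $t_v$ by a long leaf with the same label, carrying the word
$$z=(-1)^g\ 0\ (+1)^{g+\mathrm{eff}(r_0)} .$$
This word has length at most $H:=3T_1+1$ and effect $\mathrm{eff}(r_0)$. It is valid exactly from the values that are at least $g$. The resulting $H$-tree $t'$ is valid from $a$ and has output $b+kd\ge b-(D+1)d$.

Fix $b'$ as in the statement. Consider all $H$-trees with root label $X$ and with this long leaf that are valid from $a$ and whose output $b^*$ satisfies
$$b^*\equiv b'\pmod d,\qquad b^*\ge b'-Dd .$$
The tree $t'$ is one of them, because $b'\le b-d$. Let $t^*$ be a smallest one, with output $b^*$.

Suppose $b^*>b'$. Then $\mathrm{eff}(t^*)\ge T\ge\tau(d,H)$, so Lemma 5 applies with $J=d$ and gives numbers $d^*\le D$ and $k^*\ge-d$. Choose $j\in[0,d-1]$ so that $d$ divides $k^*+j$. The corresponding replacement changes the output by a multiple of $d$ that is at least $-dD$. The result is a smaller tree in the same class, a contradiction.

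Hence $b^*=b'-jd$ for some $j\in[0,D]$. Replace the long leaf of $t^*$ by $r_j$. Its input is at least $g$, and all later values rise by $jd$. We obtain a run for $(X,a,b')$ of size
$$|t^*|-|z|+|r_j|\ \le\ |t'|-|z|+|r_j|\ <\ |t| . \qquad ∎$$

Put $E=T+D^2+C^{10}$. Call a node *positive* if its effect is at least $E$, *negative* if its effect is at most $-E$, and *neutral* otherwise. Leaves are neutral.

**Corollary 7 (no cancellation).** In a minimal run, no node has both a positive and a negative child.

*Proof.* Let the children have triples $(Y,a,c)$ and $(Z,c,b)$, and suppose one is positive and the other negative. Theorem 6 and its mirror image give a period for each child. Let $p\le D^2$ be the product of these periods.

If the left child is positive, then $(Y,a,c-p)$ and $(Z,c-p,b)$ have smaller runs than the two children.

If the left child is negative, then $(Y,a-p,c)$ and $(Z,c,b-p)$ have smaller runs. By shifting, so do $(Y,a,c+p)$ and $(Z,c+p,b)$.

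Both cases contradict minimality. ∎

In particular, a positive node of a minimal run has no negative child, since its other child would then be positive.

## 4. The upper bound

A *program* is a list of trees and contexts, called *lines*. Each line is one of the following:

- a single leaf or a single hole;
- two earlier lines, at most one of them a context, joined under a new root by a rule;
- an earlier line plugged into the hole of an earlier context, with matching labels.

A program *realises* a triple if one of its lines is a run for that triple. A tree or context of size $\sigma$ can be built with $O(\sigma+1)$ lines. The $e$-th power of a pump takes $O(\log(e+2))$ further lines, by repeated squaring.

Let $a_0,b_0$ be the source and target values of the instance. Put
$$G=CE+2C^4,\qquad B_0=\max(a_0,b_0,G+E).$$
Then $B_0$ is at most exponential in the input size. In this section, *small* means bounded by a fixed polynomial in $B_0$, independent of the grammar. A triple $(X,a,b)$ is *basic* if $a,b\le B_0$ and $s(X,a,b)<\infty$.

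**Proposition 8.** Some program with a small number of lines realises all basic triples.

*Proof.* There are at most $n(B_0+1)^2$ basic triples. We treat them in order of increasing $s$ and show that each needs a small number of additional lines.

Let $t$ be a minimal run for the current triple. We may assume it is not a leaf. Call a basic triple *available* if its $s$-value is less than $|t|$. All available triples are already realised.

### Step 1: neutral nodes

Every neutral non-root node, with triple $(Y,x,y)$, has an available triple $(Y,g,h)$ with
$$g\le x,\qquad h-g=y-x. \tag{2}$$
If $x\le G$, take the node's own triple. Otherwise take $g=G$. By Lemma 4, a smallest tree with root label $Y$ and effect $y-x$ has size at most $G$, so it is valid from $G$. It is also no larger than the node's subtree.

A run for $(Y,g,h)$ is also a run for $(Y,x,y)$. So the triples of all neutral non-root nodes are already realised.

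By Corollary 7, the counter value between the two children of the root is below $B_1:=B_0+E$. It suffices to realise the triples of these children. By mirror symmetry, we need only treat a positive child $u$, and we know that $\mathrm{out}(u)\le B_1$.

A *fork* is a node with two positive children. We call a positive node $v$:

- *slow* if every downward path of positive nodes starting at $v$ contains at most $n$ forks;
- *easy* if it is not slow and $\mathrm{in}(v)\ge C^5\log\mathrm{eff}(v)$;
- *hard* otherwise.

### Step 2: slow nodes

*Claim: a slow node $v$ with small output can be realised with a small number of lines.*

Define a 2-VASS whose states are the nonterminals together with intermediate states. For each rule $Y\to Y_1Y_2$, add the following paths of two transitions, each through a fresh intermediate state.

- For each available $(Y_1,g,h)$, add a path from $Y$ to $Y_2$ with updates $(-g,0)$ and then $(h,0)$.
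- For each available $(Y_2,g,h)$, add a path from $Y$ to $Y_1$ with updates $(0,-h)$ and then $(0,g)$.

The number of states and all updates are small.

To the first transition of each pair, assign the context made of the rule, the program's run for the available triple, and a hole. To the second, assign a bare hole. Every path then spells a composition of contexts. If the path leads from configuration $Y(x,y)$ to $Y'(x',y')$ with nonnegative counters, its context turns any run for $(Y',x',y')$ into a run for $(Y,x,y)$.

Consider the nodes reachable from $v$ by downward paths of positive nodes. Call such a node an *end* if both its children are neutral. Since $v$ is slow, there are at most $2^{n+1}\le C$ forks and ends. The nodes under consideration therefore split into at most $C$ *chains*. Each chain starts at $v$ or at a child of a fork, and stops at the first fork or end.

By (2), each chain gives a run of the 2-VASS from the triple of its top node to the triple of its bottom node. Replace this run by one of the form given by (F), dropping cycles with exponent zero.

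Keep all the paths $\alpha_i,\beta_i$ fixed. Regard as unknowns the exponents $e_i\ge1$ and the inputs and outputs at both extremities of every chain. Impose the following linear conditions.

1. The values at $v$ are the given ones.
2. Each chain's path has the effect prescribed by its extremities and keeps both counters nonnegative. It suffices to require nonnegativity along each $\alpha_i$ and along the first and last iterations of each $\beta_i$.
3. At a fork, the input equals the left child's input, the left child's output equals the right child's input, and the right child's output equals the fork's output.
4. At an end with unknown values $(x,y)$, let $(Y_1,g_1,h_1)$ and $(Y_2,g_2,h_2)$ be the triples that (2) assigns to its children. Require $x\ge g_1$, $x+h_1-g_1\ge g_2$ and $y=x+(h_1-g_1)+(h_2-g_2)$.

This system has small size and has a solution. By (I), it has a solution of small bit length. Every solution describes a run for the triple of $v$. Repeated squaring of the contexts spelled by the $\beta_i$ builds this run with a small number of lines.

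### Step 3: easy nodes

*Claim: an easy node $v$ with small output can be realised with a small number of lines.*

Let $a=\mathrm{in}(v)$ and $\delta=\mathrm{eff}(v)$. Since $v$ is not slow, $t_v$ contains a fork $f$ above another fork $f'$ with the same label $Y$.

The child of $f$ whose subtree does not contain $f'$ has effect greater than $C$. Its decomposition therefore has a pump $\pi$ of size at most $C$ and effect $d\in[1,C]$. The root label $Z$ of $\pi$ occurs in the base of this child.

Take the context from $f$ to $f'$ and replace that child by its base. Shrink the other side to at most $C$ leaves by Lemma 3, treating the hole as a long leaf. This gives a pump $\kappa$ with root label $Y$ and size at most $2C$. It has a $Z$-node off the path to its hole.

By (∗), there is a tree of size at most $C^2$ that has the root label of $v$, contains the label $Y$, and has effect congruent to $\delta$ modulo $d$. Insert $\kappa^m$ into it, where
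$$m=dC(\lceil\log\delta\rceil+2)\le4C^2\log\delta.$$
The resulting tree $t_1$ has $m$ pairwise incomparable $Z$-nodes. Its effect is still congruent to $\delta$ modulo $d$, because $d$ divides $m$. Its size $\sigma$ satisfies
$$\sigma+C\le C^2+2Cm+C\le C^5\log\delta\le\min(a,\delta).$$
Here we used $\delta\ge C^{10}$ and $\log\delta\le\sqrt\delta$. Hence $R=(\delta-\mathrm{eff}(t_1))/d$ is an integer in $[0,2\delta]$.

We distribute $R$ copies of $\pi$ over these $Z$-nodes, from left to right. Set $R_0=0$, and insert $k_i$ copies at the $i$-th node, where
$$k_i=\min\bigl(1+\lfloor R_{i-1}/C\rfloor,\ R-R_{i-1}\bigr),\qquad R_i=R_{i-1}+k_i .$$
As long as $R_i<R$, we have $R_i\ge(1+1/C)^{i-1}\ge2^{\lfloor(i-1)/C\rfloor}$. For $i=m$ this last quantity is at least $2\delta$. So $R_m=R$, and the final tree has effect exactly $\delta$.

Consider a prefix of its yield. The letters of $t_1$ contribute at least $-\sigma$. For some $i$, the first $i-1$ groups of pumps are complete and contribute at least $R_{i-1}$, the $i$-th group contributes at least $-Ck_i$, and later groups have not begun. The counter is therefore at least
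$$a-\sigma+R_{i-1}-Ck_i\ \ge\ a-\sigma-C\ \ge\ 0 .$$
So the tree is a run for the triple of $v$. It can be built with $O(\sigma+C+m\log\delta)$ lines.

### Step 4: hard nodes

Call $u$ *explored*, and call every positive child of an explored hard node explored as well.

*Claim: all explored nodes have small output.*

Take a downward path of hard nodes starting at $u$, and let $B$ be the largest output on it. A node on the path is a *record* if its output exceeds all earlier outputs. Positive nodes have no negative children, so the output rises by less than $E$ at each step. There are therefore at least $(B-B_1)/E$ records.

To a record with triple $(Y,x,y)$, assign the *type* $(Y,x,d,y\bmod d)$, where $d$ is a period given by Theorem 6 for this triple. Since the node is hard, $x<C^5\log B$. So there are at most $2nC^5D^2\log B$ types.

No two records have the same type. Otherwise a node $(Y,x,y)$ would have a proper descendant $(Y,x,y')$ with $x+T\le y<y'$ and $y\equiv y'\pmod d$. Theorem 6 would give $s(Y,x,y)<s(Y,x,y')$. But both subtrees are minimal, and the descendant's is the smaller one.

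Consequently
$$B\le B_1+2nC^5D^2E\log B .$$
Since $\log B\le\sqrt B$, this gives $\sqrt B\le\sqrt{B_1}+2nC^5D^2E$, so $B$ is small. A positive child of a node on the path has output at most $B+E$. This proves the claim.

The input of a positive node is below its output, so the explored nodes have only a small number of distinct triples. Choose one explored node for each triple, and treat them in order of increasing size. Slow and easy nodes are handled by Steps 2 and 3. The children of a hard node are neutral, or explored and smaller, so a hard node needs just one more line.

This realises the triple of $u$ with a small number of lines and proves the proposition. ∎

**Proof of the upper bounds in Theorems 1 and 2.** By Proposition 8, a positive instance is realised by a program with $p$ lines, where $p$ is at most exponential in the input size. Each line has size at most $2^p$. This gives the length bound in Theorem 2.

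A nondeterministic algorithm guesses the program, writing each line as an instruction that refers to earlier lines, and checks the labels and rules. For each tree it computes the effect and the least prefix sum of the yield. For each context it does the same for the words to the left and right of the hole. Under concatenation, these pairs compose by
$$(e,\mu)\cdot(e',\mu')=\bigl(e+e',\ \min(\mu,e+\mu')\bigr).$$
All numbers have $O(p)$ bits. The algorithm accepts if some tree has the start symbol at its root, effect $b_0-a_0$, and least prefix sum at least $-a_0$. It runs in nondeterministic exponential time. ∎

## 5. The lower bound

We reduce (T) to coverability. Notation in this section is independent of the previous ones. We write terminals in binary; the normalisation of Section 2 makes them unary and preserves thinness.

The grammar will guess an integer $y$. For a fixed rational $\theta$ close to 1, the fractional parts of $\theta y,\theta^2y,\dots$ serve as a read-only tape. Approximate multiplications move along this tape, and one final comparison checks that all of them were nearly exact.

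Let the tiles be $0,\dots,K-1$, with corner tile $0$. Put $W=2^k$ and $N=W^2$, and number the cells $1,\dots,N$ row by row. Let $\Gamma_i$ be the set of triples of tiles $(c,c',c'')$ such that:

- $(c,c')$ is horizontally compatible, unless cell $i$ is in the last column;
- $(c,c'')$ is vertically compatible, unless cell $i$ is in the last row;
- $c=0$ if $i=1$.

A tiling exists exactly when there are tiles $c_1,\dots,c_{N+W}$ with
$$(c_i,c_{i+1},c_{i+W})\in\Gamma_i\qquad(1\le i\le N). \tag{3}$$
Set
$$Q=96NK,\qquad\theta=1+\frac1Q,\qquad\zeta=1+\frac1{8Q}.$$

**Lemma 9.** For any half-open intervals $I_1,\dots,I_r\subseteq[0,1)$ of length $1/Q$, there is $y\in\mathbb N$ such that the fractional part $\{\theta^jy\}$ lies in $I_j$ for all $j$.

*Proof.* Satisfy the conditions in order. Adding $hQ^{j-1}$ to $y$ leaves $\{\theta^iy\}$ unchanged for $i<j$. It changes $\theta^jy$ by $h(Q+1)^j/Q$, which equals $h/Q$ modulo 1. So some $h\in[0,Q-1]$ puts $\{\theta^jy\}$ in $I_j$. ∎

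### Gadgets

For integers $0<q<q'$, introduce the rules
$$P_{q,q'}\to(-q)\,P_{q,q'}\,(q')\ \mid\ \varepsilon .$$
We use two kinds of gadgets. Below, $x$ is the gadget's input and $h$ is the number of uses of the recursive rule.

- For a rational $\alpha=q'/q>1$ in lowest terms, $\mathrm{Mul}(\alpha)$ is $P_{q,q'}$. Its *ratio* is $\alpha$ and its *remainder* is $\rho=x-hq$.
- For a tile $c$ and a positive multiple $m$ of $8QK$, $\mathrm{Test}(c,m)$ is $(-cm/K)\,P_{m,\zeta m}\,(\zeta cm/K)$. Its ratio is $\zeta$ and its remainder is $\rho=x-cm/K-hm$.

An execution of a gadget of ratio $\alpha$ is valid exactly when $\rho\ge0$. Its output is
$$\alpha x-(\alpha-1)\rho .$$
We call $(\alpha-1)\rho$ its *loss*.

Consider a valid execution of a sequence of gadgets with total ratio at most 2, starting from $x_0$. Between gadgets, let $A$ be the product of the ratios so far, and let $x$ be the counter value. Define the *deficit* $\Delta=Ax_0-x$. A gadget of ratio $\alpha$ changes $\Delta$ to $\alpha\Delta$ plus its loss. Hence $\Delta$ never decreases, and
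$$\text{total loss so far}\ \le\ \Delta\ \le\ 2\cdot(\text{total loss so far}). \tag{4}$$

### Moving along the tape

For $p=1,2,4,\dots,N$, let
$$\lambda_p=1+\frac pQ,\qquad\mu_p=\Bigl(1-\frac p{Q+1}\Bigr)^{-1}.$$
Note that $\lambda_1=\mu_1=\theta$. Introduce the rules $U_1\to\varepsilon$, $V_1\to\varepsilon$, and for $2p\le N$,
$$U_{2p}\to U_p\,U_p\,\mathrm{Mul}(\lambda_p^2/\lambda_{2p}),\qquad V_{2p}\to V_p\,V_p\,\mathrm{Mul}(\mu_{2p}/\mu_p^2).$$
Both displayed ratios exceed 1, because $(1\pm z)^2>1\pm2z$ for $z\neq0$.

By induction, each of $U_p$ and $V_p$ consists of $p-1$ gadgets. The total ratio of $U_p$ is $\theta^p/\lambda_p$, and that of $V_p$ is $\mu_p/\theta^p$. So, up to known factors with short descriptions, they multiply and divide by $\theta^p$.

Put $\eta=\theta\lambda_W/(\zeta^3\mu_W)$. We have $\lambda_W/\mu_W\ge1-N/Q^2\ge1-\frac1{8Q}$ and $\zeta^{-1}\ge1-\frac1{8Q}$. Therefore
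$$\eta\ge\Bigl(1+\frac1Q\Bigr)\Bigl(1-\frac1{2Q}\Bigr)>1 .$$

### The grammar

Let $\gamma=\mu_N\le2$. Let $R$ be the largest numerator of $\eta$ and of the ratios in the rules for $U_p$ and $V_p$. For a positive integer $M$, put
$$m_0=\frac M\theta,\qquad m_1=\frac{M\zeta}{\theta^2},\qquad m_2=\frac{M\zeta^2}{\theta\lambda_W},\qquad\Lambda=\frac M{32KQ}.$$
All three $m_i$ lie in $[M/2,M]$.

Choose $M$ so that the $m_i$ are multiples of $8QK$, the numbers $\gamma M$ and $\Lambda$ are integers, and $\Lambda\ge8NWR$. Clearing denominators gives such an $M$ with polynomially many bits.

For a triple of tiles $(c,c',c'')$, define the *block*
$$\mathrm{Test}(c,m_0)\ \ \mathrm{Test}(c',m_1)\ \ U_W\ \ \mathrm{Test}(c'',m_2)\ \ V_W\ \ \mathrm{Mul}(\eta).$$
Its total ratio is $\zeta^3\eta\,\mu_W/\lambda_W=\theta$.

Let the nonterminal $\mathrm{Body}$ generate $N$ blocks followed by $V_N$, where the $i$-th block uses an arbitrary triple from $\Gamma_i$. The set $\Gamma_i$ depends only on whether cell $i$ is first, in the last column, or in the last row. So repeated doubling defines $\mathrm{Body}$ with polynomially many nonrecursive rules.

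The total ratio of $\mathrm{Body}$ is $\theta^N\cdot\mu_N/\theta^N=\gamma$. It contains $3N$ tests and fewer than $2NW$ other gadgets.

The start symbol has the rules
$$S\to(M)\,S\,(-\gamma M)\ \mid\ \mathrm{Body}\ (\Lambda).$$
This grammar is thin and can be built in polynomial time.

Suppose we start from 0 and use the recursive rule for $S$ exactly $y$ times. Then $\mathrm{Body}$ starts from $x_0=My$. The final counter value is $\Lambda-\Delta_{\rm end}$, where $\Delta_{\rm end}$ is the deficit after $\mathrm{Body}$. So the whole word is valid exactly when all gadgets are executed validly and $\Delta_{\rm end}\le\Lambda$.

Just before the three tests of block $i$, the product $A$ equals $\theta^{i-1}$, $\theta^{i-1}\zeta$ and $\theta^{i-1+W}\zeta^2/\lambda_W$, respectively. Assign to these tests the *positions* $j=i$, $i+1$ and $i+W$. The moduli were chosen so that $A/m=\theta^j/M$ in each case.

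For a gadget $\mathrm{Test}(c,m)$ with position $j$, entered with deficit $\Delta$, we have $Ax_0=hm+cm/K+\rho+\Delta$. Dividing by $m$ gives
$$\theta^jy=h+\frac cK+\frac{\rho+\Delta}m. \tag{5}$$

**Proposition 10.** $S$ generates a word valid from 0 if and only if a tiling exists.

*Proof.* Suppose there is a valid word. By (4), every test has $\Delta\le\Lambda$ and loss $\rho/(8Q)\le\Lambda$. Hence
$$0\le\frac{\rho+\Delta}m\le\frac{9Q\Lambda}{M/2}<\frac1K .$$
By (5), the tile used by any test with position $j$ is $c_j:=\lfloor K\{\theta^jy\}\rfloor$. This depends only on $j$, so the tiles $c_j$ satisfy (3).

Conversely, suppose the tiles $c_j$ satisfy (3). By Lemma 9, choose $y$ with
$$\{\theta^jy\}\in\Bigl[\frac{c_j}K+\frac1Q,\ \frac{c_j}K+\frac2Q\Bigr)\qquad(1\le j\le N+W).$$
In a test with position $j$, use the tile $c_j$ and $h=\lfloor\theta^jy\rfloor$. In every other gadget, take $h$ as large as possible.

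We show by induction along the gadgets that the execution is valid and that $\Delta\le\Lambda$ throughout. A gadget $\mathrm{Mul}(q'/q)$ has $0\le\rho<q$, so its loss is less than $R$. For a test entered with $\Delta\le\Lambda$, equation (5) gives
$$0<\frac M{2Q}-\Lambda\le\rho\le\frac{2M}Q .$$
So the test is valid and its loss is at most $M/(4Q^2)$. The total loss so far is therefore at most
$$2NWR+\frac{3NM}{4Q^2}\le\frac\Lambda4+\frac\Lambda4 .$$
By (4), $\Delta\le\Lambda$ still holds after the gadget. This completes the induction, and the whole word is valid. ∎

Proposition 10 reduces (T) to coverability with $a=b=0$. **This completes the proof of Theorem 1.**

**Proof of the lower bound in Theorem 2.** Keep the notation above, with $K=1$, and use the start rules
$$S'\to(M)\,S'\,(-\gamma M)\ \mid\ (M)\ \mathrm{Mul}(\theta)^N\ V_N\ (-\gamma M).$$
The $N$-fold repetition is generated by doubling, so the grammar has size $\mathrm{poly}(k)$.

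Starting from 0, the gadgets receive a value $x_0=My$ with $y\ge1$, and the final value is $-\Delta_{\rm end}$. So a word is valid exactly when all remainders are zero. This can be achieved by taking $y$ to be the product of the denominators of all the gadget occurrences.

In every valid word, the counter equals $\theta^Nx_0$ after the first $N$ gadgets. Since $Q$ and $Q+1$ are coprime, $Q^N$ divides $x_0$. Hence $x_0\ge Q^N>2^{2^k}$. ∎
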